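\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcounter{abschnitt}
\newtheorem{theorem}{Theorem}[abschnitt]
\newtheorem{koro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{abschnitt}
\newcommand{\Section}[1]{\vspace{0.9cm}\stepcounter{abschnitt}%
\centerline{\large\bf \arabic{abschnitt}. #1}\vspace{0.5cm}}
\newcommand{\B}{\mathbb{B}^n}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SO}{\mathrm{SO}(n)}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bcite}[1]{\textbf{\cite{#1}}}
\newcommand{\qed}{\hfill $\blacksquare$\vspace{0.3cm}}
\begin{document}

\begin{center}
{\Large\bf Lutwak--Petty Inequalities for \\[0.1cm] Arbitrary Reference Bodies}
\end{center}
\begin{center}
Claude\\
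Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize {\bf Abstract.}
Petty's projection inequality bounds the mean of order $-n$ of the mixed volumes of a convex body with the rotated copies of a segment. It is shown that the segment can be replaced by any convex body whose first intrinsic volume is at least six times its diameter, and by any convex body at all if a factor six is conceded. No symmetry or zonoid representation is required. This is derived from a family of sharp inequalities for mixed volumes of every degree $i$. For reference bodies in minimal position, they hold for means of order $-cn^2/\min\{i,n-i\}$, which is best possible up to the constant $c$. Lutwak--Petty inequalities for Minkowski valuations that need not be even follow.
\end{quote}

\Section{Introduction}

The projection inequality of Petty \bcite{petty} asserts that, at given volume, ellipsoids have the largest polar projection body. Lutwak \bcite{lutwak85} extended it to projection bodies of all orders. Haberl and Schuster \bcite{HS} replaced the projection body map by Minkowski valuations generated by zonoids of revolution. Berg and Schuster \bcite{BS} did the same in all orders and traced their results back to Lutwak's conjecture on affine quermassintegrals. That conjecture was proved by E.~Milman and Yehudayoff \bcite{MY}, and Hofst\"atter, Kniefacz, and Schuster \bcite{HKS} applied it to further even Minkowski valuations.

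These results compare a convex body with the rotated copies of fixed reference bodies. In each of them the resulting valuation is an average of projection functions, which permits a reduction to an affine inequality. It also excludes most reference bodies, among them simplices, cross-polytopes, and cones. In this article we prove sharp inequalities of Lutwak--Petty type without such a representation.

Let $n\geq 3$, let $\mathcal{K}^n$ be the space of convex bodies in $\mathbb{R}^n$, and let $\mathcal{K}^n_n$ consist of those with interior points. We write $V_j$ for the intrinsic volumes, $\B$ for the unit ball, $\kappa_n$ for its volume, and $V(\cdot,\ldots,\cdot)$ for mixed volumes. For $1\leq i\leq n-1$, a \emph{reference system} of degree $i$ is a tuple $\cL=(L_1,\ldots,L_{n-i})$ in $\mathcal{K}^n$ with $V(\B[i],\cL)>0$. For $K\in\mathcal{K}^n_n$, put
\[ f_K(\vartheta)=\frac{V(K[i],\vartheta L_1,\ldots,\vartheta L_{n-i})}{V(\B[i],L_1,\ldots,L_{n-i})},\qquad \vartheta\in\SO. \]
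We say that $\cL$ \emph{admits the exponent} $q>0$ if, for every $K\in\mathcal{K}^n_n$,
\begin{equation}\label{main}
\left(\int_{\SO}f_K(\vartheta)^{-q}\,d\vartheta\right)^{-1/q}\geq\left(\frac{V_n(K)}{\kappa_n}\right)^{i/n},
\end{equation}
where $d\vartheta$ is the Haar probability measure. Balls give equality. The inequality becomes stronger as $q$ grows, and it implies the classical inequality between $V_i$ and $V_n$.

Petty's inequality says that a segment admits the exponent $n$; no larger one is possible, as ellipsoids show. The theorem of Milman and Yehudayoff says the same for $n-i$ independent segments, and averaging extends this to zonoids. For $i=1$, the exponent $n$ comes from the Blaschke--Santal\'o inequality (see \bcite{HofS}). Arbitrary reference bodies occur in the higher-order Petty inequality of Haddad et al.\ \bcite{HLPRY}, but there one integrates over all linear images rather than over rotations.

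Every convex body satisfies $V_1(L)\geq\diam L$, with equality for segments. Our first result shows that Petty's inequality persists once this ratio exceeds an absolute constant.

\begin{theorem}\label{petty}
Let $i=n-1$ and suppose that $L\in\mathcal{K}^n$ is not a point. If $V_1(L)\geq 6\diam L$, then every $K\in\mathcal{K}^n_n$ satisfies
\begin{equation}\label{pettyL}
\left(\int_{\SO}V(K[n-1],\vartheta L)^{-n}\,d\vartheta\right)^{-1/n}\geq V(\B[n-1],L)\left(\frac{V_n(K)}{\kappa_n}\right)^{\frac{n-1}{n}},
\end{equation}
with equality if and only if $K$ is a ball. For arbitrary $L$, inequality (\ref{pettyL}) holds with the right hand side divided by $6$.
\end{theorem}

This is a consequence of an inequality in all degrees. Define the \emph{moment matrix} of $\cL$ by
\begin{equation}\label{defP}
P=\Id-\frac{i}{n\,V(\B[i],\cL)}\int_{\mathbb{S}^{n-1}}u\otimes u\,dS(\B[i-1],\cL,u),
\end{equation}
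where $S$ denotes the mixed area measure. Its trace is $n-i$. If $p_1\geq\cdots\geq p_n$ are its eigenvalues, let
\begin{equation}\label{deflambda}
\lambda(\cL)=\min\left\{1,\ 2-p_{n-1}-p_n,\ \frac{2+(i-1)(p_1+p_2)}{i}\right\}>0.
\end{equation}

\begin{theorem}\label{general}
Every reference system $\cL$ admits the exponent $\dfrac{n-1}{2\lambda(\cL)}$. For all smaller exponents, equality holds in (\ref{main}) only if $K$ is a ball.
\end{theorem}

What matters is that $\lambda(\cL)$ can be as small as a multiple of $1/n$. When $\cL=L[n-i]$, the matrix $P$ is scalar precisely if the area measure $S_{n-i}(L,\cdot)$ is isotropic. This is the case if $L$ has an irreducible symmetry group. By a result of Giannopoulos and V.~Milman \bcite{GM}, it is also the case if $L$ minimizes $V_{n-i}$ among its linear images of the same volume. Hence every $L\in\mathcal{K}^n_n$ has such a position.

\begin{theorem}\label{isotropic}
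If $L\in\mathcal{K}^n_n$ and $S_{n-i}(L,\cdot)$ is isotropic, then $L[n-i]$ admits the exponent
\[ \frac{n(n-1)}{4\min\{i,n-i+1\}}. \]
This order is optimal: there is an absolute constant $C$ and, for all large $n$, a body $L$ with the symmetries of the cube such that $L[n-i]$ admits no exponent above $Cn^2/\min\{i,n-i\}$, for any $i$.
\end{theorem}

For instance, in degree $n-1$ the regular simplex and the cross-polytope admit the exponent $n(n-1)/8$. For such $L$, the set of rotations with $f_K(\vartheta)\leq e^{-t}(V_n(K)/\kappa_n)^{(n-1)/n}$ has measure at most $e^{-tn(n-1)/8}$, whatever the shape of $K$.

Now let $L$ be a convex body of revolution with axis $\bar e\in\mathbb{S}^{n-1}$, not a point, and write $L(\vartheta\bar e)=\vartheta L$. It generates a mixed Minkowski valuation $\Phi^L$ by
\[ h(\Phi^L(K_1,\ldots,K_{n-1}),u)=\int_{\mathbb{S}^{n-1}}h(L(v),u)\,dS(K_1,\ldots,K_{n-1},v). \]
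When $L$ is a zonoid, these are the operators of \bcite{BS}. As there, a star denotes the polar body.

\begin{koro}\label{valuations}
If $V_1(L)\geq6\diam L$, then among $K_1,\ldots,K_{n-1}\in\mathcal{K}^n_n$ the product
\[ V_n(\Phi^{L,*}(K_1,\ldots,K_{n-1}))\,V_n(K_1)\cdots V_n(K_{n-1}) \]
is maximized precisely by Euclidean balls. For arbitrary $L$, it is at most $6^n$ times its value at balls.
\end{koro}

The first statement applies, for $n\geq25$, to the cone with base $\B\cap\bar e^{\bot}$ and apex $\bar e$, for which $\Phi^L$ is not even.

We expect that every reference system admits the exponent $n$, but we do not prove this. In particular, the hypothesis $V_1(L)\geq6\diam L$ forces $n\geq23$, and for bodies close to a segment we obtain (\ref{pettyL}) only up to a constant. As further evidence, we verify (\ref{pettyL}) for all $L$ when $K$ is an ellipsoid, the case in which Petty's inequality is an equality.

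\begin{theorem}\label{ellipsoids}
Let $i=n-1$. If $K$ is an ellipsoid, then (\ref{main}) holds for every reference body $L$ and every $q>0$ with $q(p_1-p_n)\leq n$, in particular for $q=n$.
\end{theorem}

The proof of Theorem \ref{general} uses no symmetrization. We represent mixed area measures by measures on flags, in the spirit of Hug, Rataj, and Weil \bcite{HRW}. An iteration of Lutwak's mixed bodies \bcite{lutwak86}, similar to Ivaki's iteration of curvature images \bcite{ivaki}, then bounds mixed volumes by the entropy of a random flag. Finally, a Brascamp--Lieb inequality on $\SO$, of the type found by Carlen, Lieb, and Loss \bcite{CLL} and by Barthe et al.\ \bcite{BCLM}, shows that this flag carries at most the fraction $\lambda(\cL)$ of the entropy of the rotation.

\Section{Background material}

Here we list the facts about mixed volumes and entropy that are used below. Our reference for convex bodies is Schneider's book \bcite{schneider}. The uniform probability measure on $\mathbb{S}^{n-1}$ is denoted by $\sigma$.

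Mixed volumes and mixed area measures are related by
\begin{equation}\label{mixed}
V(K_1,\ldots,K_n)=\frac1n\int_{\mathbb{S}^{n-1}}h(K_n,u)\,dS(K_1,\ldots,K_{n-1},u).
\end{equation}
The Aleksandrov--Fenchel inequality implies that, for $1\leq m\leq n$ and any tuple $\mathcal{C}$ of $n-m$ convex bodies,
\begin{equation}\label{AF}
V(K_1,\ldots,K_m,\mathcal{C})^m\geq\prod_{r=1}^mV(K_r[m],\mathcal{C}).
\end{equation}
It also implies that the sequences $V(K[n-j],\B[j])$ and $V_j(K)$ are log-concave in $j$. Hadwiger's characterization theorem and the classical isoperimetric inequalities give
\begin{equation}\label{mean}
\int_{\SO}f_K(\vartheta)\,d\vartheta=\frac{V_i(K)}{V_i(\B)}\geq\left(\frac{V_n(K)}{\kappa_n}\right)^{i/n},
\end{equation}
with equality only for balls.

We call $K$ \emph{smooth} if it is of class $C^\infty_+$. In that case $R_K(u)$, the restriction to $u^\bot$ of the Hessian of $h(K,\cdot)$, is positive definite, and we put $F_K=\det R_K$. For smooth bodies, the density of $S(K_1,\ldots,K_{n-1},\cdot)$ with respect to $n\kappa_n\sigma$ is the mixed discriminant $D(R_{K_1},\ldots,R_{K_{n-1}})$. Conversely, every positive $F\in C^\infty(\mathbb{S}^{n-1})$ with $\int uF\,d\sigma=0$ equals $F_K$ for a smooth body $K$, by Minkowski's existence theorem and the regularity theorem of Pogorelov and Cheng--Yau \bcite{CY}. The affine isoperimetric inequality states that
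\begin{equation}\label{affine}
\int_{\mathbb{S}^{n-1}}F_K^{\frac{n}{n+1}}\,d\sigma\leq1\qquad\text{if }V_n(K)=\kappa_n.
\end{equation}

Let $R$ be positive definite on an $m$-dimensional Euclidean space, and let $R|_G$ be the restriction of this form to a subspace $G$. The Furstenberg--Tzkoni formula \bcite{FT} reads
\begin{equation}\label{FT}
\int_{\mathrm{Gr}_{m,r}}\det(R|_G)^{-m/2}\,dG=(\det R)^{-r/2},
\end{equation}
where $dG$ is the invariant probability measure.

If a probability measure $\mu$ on a compact homogeneous space has density $\rho$ with respect to the invariant probability measure $dx$, its \emph{entropy} is $\Ent(\mu)=\Ent(\rho)=\int\rho\log\rho\,dx$. This is a non-negative convex functional, and Jensen's inequality gives, for bounded $g$,
\begin{equation}\label{gibbs}
\int g\,d\mu\leq\Ent(\mu)+\log\int e^g\,dx.
\end{equation}

\Section{Moment matrices and flag measures}

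We first describe the moment matrix of a single body in geometric terms.

\begin{lem}\label{moment}
Let $j=n-i$, let $V_j(L)>0$, and let $P$ be the moment matrix of $L[j]$. For every $n\times n$ matrix $Z$,
\begin{equation}\label{derivative}
\frac{d}{dt}\Big|_{t=0}V_j((\Id+tZ)L)=\tr(ZP)\,V_j(L).
\end{equation}
Moreover, for every $e\in\mathbb{S}^{n-1}$,
\begin{equation}\label{twosided}
1-\frac{V_j(L|e^\bot)}{V_j(L)}\leq e\cdot Pe\leq\diam L\;\frac{V_{j-1}(L)}{V_j(L)}.
\end{equation}
\end{lem}

\noindent{\it Proof.} Let $g=\Id+tZ$ and $B_t=g^{-1}\B$. Up to a constant, $V_j(gL)$ equals $\det g\cdot V(B_t[i],L[j])$. By (\ref{mixed}),
\[ V(B_t[i],L[j])-V(\B[i],L[j])=\frac1n\sum_{r=0}^{i-1}\int(h(B_t,\cdot)-1)\,dS(B_t[r],\B[i-1-r],L[j],\cdot). \]
Since $h(B_t,u)=1-t\,u\cdot Zu+O(t^2)$ uniformly and mixed area measures are weakly continuous, (\ref{derivative}) follows from (\ref{defP}).

The bodies $L_a=(\Id+(a-1)e\otimes e)L$, $a\geq0$, form a shadow system. Hence $\varphi(a)=V_j(L_a)$ is convex by Shephard's theorem \bcite{shephard}, and (\ref{derivative}) gives $\varphi'(1)=(e\cdot Pe)V_j(L)$. The left inequality in (\ref{twosided}) is $\varphi(0)\geq\varphi(1)-\varphi'(1)$. For the right one, note that $L_a\subseteq L|e^\bot+a(L|\mathbb{R}e)$, so that
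\[ \varphi(a)\leq V_j(L|e^\bot)+a\diam L\cdot V_{j-1}(L|e^\bot). \]
Now use $\varphi'(1)\leq\lim_{a\to\infty}\varphi(a)/a$ and $V_{j-1}(L|e^\bot)\leq V_{j-1}(L)$. \qed

In particular, $P$ is positive semi-definite. We note in passing that summing the left inequality in (\ref{twosided}) over an orthonormal basis yields
\[ (n-j)V_j(L)\leq\sum_{r=1}^nV_j(L|e_r^\bot). \]
This was conjectured by Betke and McMullen \bcite{BM}. The earlier proofs known to us cover $j\in\{1,n-2,n-1\}$ and zonoids (see \bcite{CG,CGG}).

Let $\mathcal{F}$ be the manifold of \emph{flags} $(u,G)$, where $u\in\mathbb{S}^{n-1}$ and $G\subseteq u^\bot$ is a subspace of dimension $i-1$. The group $\SO$ acts transitively on $\mathcal{F}$. We write $\pr_G$ for the orthogonal projection onto $G$. If $i=1$, determinants on $G$ are understood to be $1$.

\begin{lem}\label{flag}
Let $\cL$ consist of smooth bodies and satisfy $V(\B[i],\cL)=\kappa_n$. There is a probability measure $\tau$ on $\mathcal{F}$ such that, for all smooth $K$ and all $\xi\in C(\mathbb{S}^{n-1})$,
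\begin{equation}\label{flagrep}
\int_{\mathbb{S}^{n-1}}\xi\,dS(K[i-1],\cL,\cdot)=n\kappa_n\int_{\mathcal{F}}\xi(u)\det(R_K(u)|_G)\,d\tau(u,G).
\end{equation}
It satisfies
\begin{equation}\label{flagmoments}
\int_{\mathcal{F}}u\otimes u\,d\tau=\frac1i(\Id-P),\qquad\int_{\mathcal{F}}\pr_G\,d\tau=\frac{i-1}{i}(\Id-P).
\end{equation}
\end{lem}

\noindent{\it Proof.} If $v_1,\ldots,v_{n-i}\in u^\bot$ are linearly independent and $G$ is their orthogonal complement in $u^\bot$, then
\[ D(R[i-1],v_1\otimes v_1,\ldots,v_{n-i}\otimes v_{n-i})=\frac{(i-1)!}{(n-1)!}\,|v_1\wedge\cdots\wedge v_{n-i}|^2\det(R|_G). \]
Choose $u$ according to $\sigma$. Given $u$, let the $v_r$ be independent centered Gaussian vectors in $u^\bot$ with covariances $R_{L_r}(u)$. Let $\tau$ be the distribution of $(u,G)$, weighted by the factor in front of $\det(R|_G)$. Multilinearity of $D$ gives (\ref{flagrep}). Taking $K=\B$ shows that $\tau$ is a probability measure and proves the first identity in (\ref{flagmoments}).

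Fix $e\in\mathbb{S}^{n-1}$ and let $\xi(u)=(u\cdot e)^2$. For small $t$, there is a smooth body $K_t$ with support function $1+t\xi$ on the sphere, and $R_{K_t}(u)$ is the restriction of $\Id+t(2e\otimes e-\xi(u)\Id)$ to $u^\bot$. By (\ref{mixed}) and (\ref{flagrep}),
\[ V(K_t[i],\cL)=\kappa_n\int_{\mathcal{F}}(1+t\xi(u))\det(R_{K_t}(u)|_G)\,d\tau. \]
Differentiating at $t=0$, and using multilinearity on the left, we obtain
\[ i\int\xi\,d\tau=\int\left(\xi+2|\pr_Ge|^2-(i-1)\xi\right)d\tau. \]
Thus $\int|\pr_Ge|^2\,d\tau=(i-1)\int\xi\,d\tau$, which is the second identity. \qed

\Section{Entropy of random flags}

In this section $\cL$ and $\tau$ are as in Lemma \ref{flag}, and $\pi$ is a probability measure on $\SO$ with smooth positive density $\rho$. Choose $\vartheta$ and $(u,G)$ independently according to $\pi$ and $\tau$, and let $\nu$ be the distribution of the flag
\[ (U,\Gamma)=(\vartheta u,\vartheta G). \]
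The density of $\nu$ lies between $\min\rho$ and $\max\rho$. The proof of the next lemma is the heat flow argument of \bcite{CLL,BCLM}.

\begin{lem}\label{BL}
$\Ent(\nu)\leq\lambda(\cL)\,\Ent(\pi)$.
\end{lem}

\noindent{\it Proof.} Give $\SO$ the bi-invariant metric $|\Omega|^2=\frac12\tr(\Omega^T\Omega)$ on $\mathfrak{so}(n)$. For $x=(u,G)\in\mathcal{F}$, let $H_x$ be the stabilizer of $x$, and let $\Pi_x$ be the orthogonal projection of $\mathfrak{so}(n)$ onto the complement of its Lie algebra. With $W=u^\bot\cap G^\bot$, that Lie algebra is $\mathfrak{so}(G)\oplus\mathfrak{so}(W)$. Therefore, in terms of the Hilbert--Schmidt norm,
\[ |\Pi_x\Omega|^2=|\Omega u|^2+\|\pr_W\Omega\,\pr_G\|^2=|\Omega u|^2+\|\pr_G\Omega\,\pr_W\|^2. \]
This is at most $\tr(\Omega^T\Omega A)$ for both $A=u\otimes u+\pr_G$ and $A=u\otimes u+\pr_W=\Id-\pr_G$. By (\ref{flagmoments}), the $\tau$-averages of these two matrices are $\Id-P$ and $(\Id+(i-1)P)/i$. If $A$ is diagonal with entries $\alpha_r$, then $\tr(\Omega^T\Omega A)=\sum_{r<s}(\alpha_r+\alpha_s)\Omega_{rs}^2$. Together with $|\Pi_x\Omega|\leq|\Omega|$, this shows that
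\begin{equation}\label{spread}
\int_{\mathcal{F}}|\Pi_x\Omega|^2\,d\tau(x)\leq\lambda(\cL)\,|\Omega|^2,\qquad\Omega\in\mathfrak{so}(n).
\end{equation}

Let $\rho^x(\vartheta)=\int_{H_x}\rho(\vartheta h)\,dh$. The distribution of $\vartheta x$ has entropy $\Ent(\rho^x)$, so convexity gives $\Ent(\nu)\leq\int\Ent(\rho^x)\,d\tau(x)$. Define $\nabla\rho(\vartheta)\in\mathfrak{so}(n)$ by differentiating along the curves $\vartheta e^{t\Omega}$, and let $I(\rho)=\int|\nabla\rho|^2/\rho$. Since $\rho^x$ is right $H_x$-invariant and $\Pi_x$ commutes with $\mathrm{Ad}_h$ for $h\in H_x$,
\[ \nabla\rho^x(\vartheta)=\Pi_x\nabla\rho^x(\vartheta)=\int_{H_x}\mathrm{Ad}_h\Pi_x\nabla\rho(\vartheta h)\,dh. \]
The Cauchy--Schwarz inequality yields $I(\rho^x)\leq\int|\Pi_x\nabla\rho|^2/\rho$. Hence, by (\ref{spread}),
\[ \int_{\mathcal{F}}I(\rho^x)\,d\tau(x)\leq\lambda(\cL)\,I(\rho). \]
Apply this to the heat evolution $\rho_t$ of $\rho$. The heat flow commutes with $\rho\mapsto\rho^x$, and $\Ent(\rho)=\int_0^\infty I(\rho_t)\,dt$. Integrating over $t$ completes the proof. \qed

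The geometry of $K$ enters through the following estimate.

\begin{prop}\label{iteration}
If $K$ is smooth and $V_n(K)=\kappa_n$, then
\[ \int_{\SO}\log f_K\,d\pi\geq-\frac{2}{n-1}\,\Ent(\nu). \]
\end{prop}

\noindent{\it Proof.} Let $\nu_1$ be the distribution of $U$ and $\rho_1$ its density. Put $E_1=\Ent(\nu_1)$ and $E_2=\Ent(\nu)-E_1$. By the chain rule, $E_2$ is the mean entropy of the conditional distribution of $\Gamma$ given $U$, so $E_2\geq0$. For smooth $M$ of volume $\kappa_n$, define
\[ \ell(M)=\int_{\SO}\log f_M\,d\pi,\qquad a(M)=\int_{\mathbb{S}^{n-1}}\log F_M\,d\nu_1. \]
From (\ref{gibbs}) and (\ref{affine}) we get
\begin{equation}\label{upper}
a(M)\leq\frac{n+1}{n}\,E_1.
\end{equation}

Given $M$, the measure
\[ \int_{\SO}f_M(\vartheta)^{-1}S(M[i-1],\vartheta\cL,\cdot)\,d\pi(\vartheta) \]
has a smooth positive density and centroid at the origin. It is therefore the surface area measure of a smooth body $\widetilde M$. Write $\widetilde M=tM'$ with $t>0$ and $V_n(M')=\kappa_n$. We claim that
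\begin{equation}\label{step}
\ell(M')\leq\ell(M),\qquad a(M')\geq\frac{i-1}{n-1}\,a(M)+E_1-\frac{2E_2}{n-1}-\ell(M).
\end{equation}

By (\ref{mixed}), $V(\widetilde M[n-1],M)=\kappa_n$, so (\ref{AF}) with $m=n$ gives $t\leq1$. By (\ref{mixed}) and (\ref{AF}) with $m=i$,
\[ t^{n-1}=\frac{V(\widetilde M[n-1],M')}{\kappa_n}=\int\frac{V(M',M[i-1],\vartheta\cL)}{\kappa_nf_M(\vartheta)}\,d\pi(\vartheta)\geq\int\left(\frac{f_{M'}}{f_M}\right)^{1/i}d\pi. \]
The first inequality in (\ref{step}) now follows from Jensen's inequality.

Formula (\ref{flagrep}) holds for $\vartheta\cL$ with the image of $\tau$ under $\vartheta$. Consequently,
\[ F_{\widetilde M}(U)=\rho_1(U)\;\mathbb{E}\left[f_M(\vartheta)^{-1}\det(R_M(U)|_\Gamma)\,\middle|\,U\right]. \]
Since $t\leq1$, we have $F_{M'}\geq F_{\widetilde M}$. Taking logarithms and applying Jensen's inequality to the conditional expectation, we obtain
\[ a(M')\geq E_1-\ell(M)+\mathbb{E}\log\det(R_M(U)|_\Gamma). \]
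Given $U$, apply (\ref{gibbs}) on the Grassmannian of $U^\bot$ to the function $G\mapsto-\frac{n-1}{2}\log\det(R_M(U)|_G)$. By (\ref{FT}), averaging over $U$ gives
\[ \mathbb{E}\log\det(R_M(U)|_\Gamma)\geq\frac{i-1}{n-1}\,a(M)-\frac{2E_2}{n-1}. \]
This proves (\ref{step}).

Now let $K_0=K$ and $K_{r+1}=K_r'$. Put $\beta=\frac{i-1}{n-1}\in[0,1)$ and $c=E_1-\frac{2E_2}{n-1}-\ell(K)$. By (\ref{step}), $\ell(K_r)\leq\ell(K)$ and thus $a(K_{r+1})\geq\beta a(K_r)+c$ for all $r$. It follows that $\liminf_ra(K_r)\geq c/(1-\beta)$. Comparison with (\ref{upper}) yields $c\leq(1-\beta)\frac{n+1}{n}E_1\leq\frac{n+1}{n}E_1$, that is,
\[ \ell(K)\geq-\frac{E_1}{n}-\frac{2E_2}{n-1}\geq-\frac{2}{n-1}\,\Ent(\nu). \]

\vspace{-0.6cm}\qed

\Section{Proof of the main results}

We begin with the general inequality and then specialize it.

\vspace{0.3cm}

\noindent{\it Proof of Theorem \ref{general}.} Let $q=(n-1)/(2\lambda(\cL))$. The number $\lambda(\cL)$ depends continuously on $\cL$. The function $f_K$ is positive and depends continuously on $K\in\mathcal{K}^n_n$ and $\cL$, uniformly in $\vartheta$. We may therefore assume that all bodies are smooth and, by homogeneity, that $V_n(K)=V(\B[i],\cL)=\kappa_n$.

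Let $\pi$ have density $f_K^{-q}/\int f_K^{-q}\,d\vartheta$. By Proposition \ref{iteration} and Lemma \ref{BL},
\[ \log\int_{\SO}f_K^{-q}\,d\vartheta=-q\int\log f_K\,d\pi-\Ent(\pi)\leq\left(\frac{2q\lambda(\cL)}{n-1}-1\right)\Ent(\pi)=0. \]
This is (\ref{main}).

Suppose that general $K$ and $\cL$ give equality for some $q'<q$. Then the means of $f_K$ of orders $-q'$ and $-q$ coincide, so $f_K$ is constant. Hence equality holds in (\ref{mean}), and $K$ is a ball. \qed

The next result contains the sharp part of Theorem \ref{petty} as the case $j=1$.

\begin{koro}\label{diameter}
If $1\leq j\leq n-1$ and $V_j(L)\geq6\diam L\cdot V_{j-1}(L)>0$, then $L[j]$ admits the exponent $n$, with equality only for balls.
\end{koro}

\noindent{\it Proof.} By (\ref{twosided}), $p_1\leq1/6$. Since $\tr P=j$, it follows that $i=n-j\geq5n/6$. The mean width of $L$ is at most $\diam L$, and $V_1(\B)\leq\sqrt{2\pi n}$. So log-concavity of the intrinsic volumes gives
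\[ 6\diam L\leq\frac{V_j(L)}{V_{j-1}(L)}\leq V_1(L)\leq\sqrt{\frac{\pi n}{2}}\,\diam L. \]
Thus $n\geq23$, and
\[ \lambda(L[j])\leq\frac13+\frac{5}{3i}\leq\frac13+\frac2n<\frac{n-1}{2n}. \]
Now apply Theorem \ref{general}. \qed

\noindent{\it Proof of Theorem \ref{petty}.} It remains to consider the case $V_1(L)<6\diam L$. Let $I\subseteq L$ be a segment of length $\diam L$. Then $V(K[n-1],\vartheta L)\geq V(K[n-1],\vartheta I)$, while $V(\B[n-1],I)\geq\frac16V(\B[n-1],L)$. Petty's projection inequality \bcite{petty}, which is (\ref{pettyL}) for $I$, gives the claim. \qed

\noindent{\it Proof of Corollary \ref{valuations}.} Since $h(L(v),u)=h(L(u),v)$, we have
\[ h(\Phi^L(K_1,\ldots,K_{n-1}),\vartheta\bar e)=nV(K_1,\ldots,K_{n-1},\vartheta L)>0. \]
By the polar coordinate formula for volume, (\ref{AF}) with $m=n-1$, and H\"older's inequality,
\[ V_n(\Phi^{L,*}(K_1,\ldots,K_{n-1}))\leq\frac{\kappa_n}{n^n}\prod_{r=1}^{n-1}\left(\int_{\SO}V(K_r[n-1],\vartheta L)^{-n}\,d\vartheta\right)^{\frac1{n-1}}, \]
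with equality for balls. Apply Theorem \ref{petty} to each factor. \qed

\noindent{\it Proof of Theorem \ref{isotropic}.} If $S_{n-i}(L,\cdot)$ is isotropic, then $P=\frac{n-i}{n}\Id$. The last two numbers in (\ref{deflambda}) are then $2i/n$ and $2(n-i+1)/n$, and the first statement follows from Theorem \ref{general}.

In the rest of the proof, $c$ and $C_1,C_2,C_3$ are positive absolute constants. Let $Q$ be the centered cube of volume $\kappa_n$. Then $Q\subseteq3\B$ and $V(Q[n-j],\B[j])=\kappa_n\gamma_j$, where $\gamma_j=\kappa_j\kappa_n^{-j/n}$. By Stirling's formula, $\gamma_j\leq(C_1n/j)^{j/2}$, and $\gamma_m=2^{n/4+o(n)}$ for $m=\lfloor n/2\rfloor$. For $0<\varepsilon<1$, Steiner's formula gives
\[ \frac{V_n(Q+\varepsilon\B)}{\kappa_n}=\sum_{j=0}^n\binom nj\varepsilon^j\gamma_j\leq(n+1)\,e^{C_2\varepsilon^{2/3}n}. \]
Fix a small absolute $\varepsilon$, let $L$ be the dilate of $Q+\varepsilon\B$ of volume $\kappa_n$, and put $b_j=\log(V(L[n-j],\B[j])/\kappa_n)$. The estimates above show that $b_m\geq cn$ for large $n$. The sequence $b_j$ is concave and $b_0=b_n=0$. Hence $b_i\geq ck$, where $k=\min\{i,n-i\}$.

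Let $\eta=\min\{1,c\varepsilon/8\}$ and suppose that $\vartheta$ is within distance $\eta$ of $\Id$ in the operator norm. Since $\varepsilon\B\subseteq Q+\varepsilon\B\subseteq4\B$, both $\vartheta L$ and $\vartheta^{-1}L$ are contained in $(1+c/2)L$. Thus
\[ V(L[i],\vartheta L[n-i])=V(\vartheta^{-1}L[i],L[n-i])\leq e^{ck/2}\kappa_n. \]
For the reference system $L[n-i]$ and $K=L$, this means that $f_K(\vartheta)\leq e^{-ck/2}$. The group $\SO$ has an $\eta$-net with at most $(3/\eta)^{n^2}$ elements, so these $\vartheta$ form a set of measure at least $e^{-C_3n^2}$. Consequently, (\ref{main}) can hold only if $qck/2\leq C_3n^2$. \qed

\noindent{\it Proof of Theorem \ref{ellipsoids}.} We may assume that $K=A^{-1}\B$ with $\det A=1$. Then $f_K(\vartheta)=V_1(A\vartheta L)/V_1(L)$. Let $e_1,\ldots,e_n$ be an orthonormal basis with $Pe_j=p_je_j$. Write $A\vartheta=OT$, where $O$ is orthogonal and $T$ is upper triangular in this basis, with positive diagonal entries $t_j$. Then
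\[ \Delta_j(\vartheta):=|A\vartheta e_1\wedge\cdots\wedge A\vartheta e_j|=t_1\cdots t_j,\qquad\Delta_n=1. \]

The function $g\mapsto V_1(gL)$ is a multiple of $\int h(L,g^Tu)\,d\sigma(u)$ and hence convex on the space of all matrices. By (\ref{derivative}) and $\tr P=1$, it satisfies $V_1(TL)\geq\tr(TP)V_1(L)$. Since $p_j\geq0$, the inequality of arithmetic and geometric means gives
\[ f_K(\vartheta)\geq\sum_{j=1}^np_jt_j\geq\prod_{j=1}^nt_j^{p_j}=\prod_{j=1}^{n-1}\Delta_j(\vartheta)^{p_j-p_{j+1}}. \]
By (\ref{FT}) with $R=A^TA$, we have $\int\Delta_j^{-n}\,d\vartheta=1$ for every $j$. The numbers $q(p_j-p_{j+1})/n$ are non-negative and their sum is at most $1$. H\"older's inequality therefore yields $\int f_K^{-q}\,d\vartheta\leq1$. \qed

\end{document}
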